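\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ran}{\operatorname{Ran}}

\begin{document}
\title[Inverse scattering in a periodic medium]{Inverse scattering at fixed energy in a two-dimensional periodic medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

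\begin{abstract}
Let $V$ be a real bounded potential on $\rr^2$, periodic with respect to a lattice, and let $\la$ be a point of the spectrum of $-\Delta+V$ outside a discrete set of thresholds. We prove that the scattering amplitude of the Bloch waves of energy $\la$ determines any real defect $W\in e^{-\gamma|x|}L^\infty(\rr^2)$, provided $\gamma$ exceeds a constant which depends only on the lattice and on $\|V-\la\|_{L^\infty}$. Neither $V$ nor $W$ needs to be small or continuous. It suffices to know the amplitude for incoming and outgoing quasimomenta in two infinite sets.
\end{abstract}

\maketitle

\section{Introduction}

We study whether a localized defect in a planar crystal can be recovered from the way it scatters waves of a single energy. The crystal is described by $H_0=-\Delta+V$, where $V\in L^\infty(\rr^2)$ is real and periodic with respect to a lattice $\Gamma$. The defect is a decaying potential $W$. The same equation governs transverse magnetic waves in a photonic crystal, where the coefficients are usually discontinuous.

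In the homogeneous plane, $V=0$, Novikov \cite{Nov} proved uniqueness for small exponentially decaying $W$, while Grinevich and Novikov \cite{GrNo} found non-zero Schwartz potentials which are transparent at one energy. Bukhgeim's theorem \cite{Bu} gives uniqueness for compactly supported potentials of any size; see \cite{BIY,Fe} for rough potentials. Guillarmou, Salo and Tzou \cite{GST} treated $C^{1,\alpha}$ potentials which decay faster than every Gaussian.

In dimension three and higher, exponential decay is sufficient when the background is homogeneous \cite{Nov2,ER,UhVa}. There are also fixed energy results for layered media \cite{GuRa,We} and for finitely supported perturbations of discrete lattices \cite{IsMo,AIM}. For periodic Schr\"odinger operators the direct scattering theory is well developed \cite{BiYa,GeNi2}. To our knowledge, however, the inverse problem at fixed energy in a periodic plane has been open, even for compactly supported $W$.

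There are two obstacles. First, the data involve only propagating Bloch waves, and one has to pass from these to exponentially growing solutions. For $V=0$ this can be done by a Paley--Wiener division argument, as in \cite{UhVa,GST}. Kuchment and Vainberg \cite{KuVa} gave the Floquet version of this division, conditional on the irreducibility of the complex Fermi variety. The second obstacle belongs to dimension two. Bukhgeim's solutions have quadratic phases, which cannot be integrated against an exponentially decaying defect. Solutions with linear phases are controlled only for large complex frequencies, and may fail to exist at the others.

We use linear phases only. Let $G^j_\zeta$ be the inverse of $H_0+W_j-\la$ adapted to an exponential weight with parameter $\zeta\in\cc$, in the manner of Faddeev \cite{Fa}. Its differential in $\zeta$ has rank at most two, and its range consists of complex geometric optics solutions. Since $\oint dG_\zeta^1=0$, these solutions satisfy a linear relation along any closed contour on which they exist. Equality of the scattering amplitudes lets us carry this relation over to the second equation, which gives
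\[
\oint G^2_\zeta\,(W_1-W_2)\,dG^1_\zeta=0 .
\]
After one differentiation in $x$, the limit of this identity over large contours says that the Cauchy transform of $W_1-W_2$ vanishes. Because the decay rate is finite, we can compare the two equations only on bounded ranges of weights, and the identity has to be assembled from local pieces.

Several ingredients are adapted from earlier work. For $V=0$, the formula for $dG_\zeta$ underlies the $\bar\pl$ method \cite{GrMa,Nov}. Analytic continuation in the complex frequency for exponentially decaying potentials goes back to \cite{Nov,Nov2}. Lakshtanov, Novikov and Vainberg \cite{LNV} work on a large contour enclosing the exceptional frequencies. The description of a planar Fermi curve as two sheets joined by handles is found in \cite{Kr,FKT}; we prove the small part of it that we need.

To state the result, let $\Gamma^*$ be the dual lattice and let $E_1\leq E_2\leq\dots$ be the band functions of $H_0$. A \emph{Bloch wave} of quasimomentum $k\in\cc^2$ is a solution of $(H_0-\la)\psi=0$ such that $e^{-ik\cdot x}\psi$ is periodic. The real Fermi curve $F_\la\subset\rr^2/\Gamma^*$ is the set of real quasimomenta of non-zero Bloch waves. We call $\la$ \emph{admissible} if
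\begin{enumerate}
\item[(a)] $\min E_n<\la<\max E_n$ for some $n$;
\item[(b)] the limit $R^+=\lim_{\eps\downarrow0}(H_0-\la-i\eps)^{-1}$ exists in the norm of bounded operators from $\cjg x\cjd^{-2}L^2$ to $\cjg x\cjd^{2}L^2$.
\end{enumerate}
Condition (a) implies that $F_\la$ is infinite. By the limiting absorption principle of G\'erard and Nier \cite{GeNi,GeNi2,NiGe}, condition (b) holds outside a discrete subset of $\rr$. Hence all points of the spectrum of $H_0$ outside a discrete set are admissible.

For Bloch waves $\psi,\psi'$ with real quasimomenta, the \emph{scattering amplitude} is
\begin{equation}\label{amplitude}
a_W(\psi,\psi')=\int_{\rr^2}Wu\,\overline{\psi'}\,dx,\qquad\text{where }\ u+R^+Wu=\psi .
\end{equation}
Up to normalization this is the kernel of $S(\la)-{\rm Id}$, where $S(\la)$ is the scattering matrix \cite{BiYa}. We show in Lemma \ref{solvable} that $u$ exists and is unique for the defects considered below.

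\begin{theorem}\label{mainth}
For each lattice $\Gamma\subset\rr^2$ there is a constant $C_\Gamma$ with the following property. Let $V\in L^\infty(\rr^2)$ be real and $\Gamma$-periodic, let $\la$ be admissible, and let
\[
W_1,W_2\in e^{-\gamma|x|}L^\infty(\rr^2;\rr),\qquad \gamma\geq C_\Gamma(1+\|V-\la\|_{L^\infty}).
\]
Let $I,I'$ be infinite subsets of $F_\la$. Assume that $a_{W_1}(\psi,\psi')=a_{W_2}(\psi,\psi')$ for all Bloch waves $\psi$ with quasimomentum in $I$ and $\psi'$ with quasimomentum in $I'$. Then $W_1=W_2$.
\end{theorem}

The lower bound on $\gamma$ does not depend on the size of the defects. For faster decay it imposes no restriction at all.

\begin{coro}\label{cor}
Let $V\in L^\infty(\rr^2)$ be real and periodic. The scattering amplitude at any one admissible energy determines $W$ among the real bounded functions which decay faster than every exponential. In particular, no non-zero real bounded defect of compact support is transparent at an admissible energy.
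\end{coro}

By \cite{GrNo}, the decay assumption cannot be relaxed to the Schwartz class. We do not decide whether Theorem \ref{mainth} holds for every $\gamma>0$ in every crystal.

Section \ref{sec_bloch} describes the complex Fermi curve and proves a division lemma. The operators $G_\zeta$ of the crystal are constructed and differentiated in Section \ref{sec_green}, and the defects are added in Section \ref{sec_cgo}. In Section \ref{sec_scattering} we solve the direct problem and propagate the equality of amplitudes to all exponential weights. Section \ref{sec_identify} contains the contour identity and the end of the proof. An elementary lemma on sources which do not radiate is left to the appendix.

\section{Complex Bloch waves}\label{sec_bloch}

\subsection{The Floquet transform}
After a dilation we may assume that $\T=\rr^2/\Gamma$ has area $1$, so that $\T^*=\rr^2/\Gamma^*$ has area $4\pi^2$. Real vectors are identified with complex numbers, and we write $z=x_1+ix_2$. The pairing $\cjg f,g\cjd=\int fg$ is bilinear. We denote by $A^t$ the corresponding transpose and by $a\otimes b$ the operator $f\mapsto \cjg b,f\cjd a$. Set
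\[
q=V-\la,\qquad L_0=-\Delta+q,\qquad D_+=-2i\pl_{\bar z},\qquad D_-=-2i\pl_z .
\]
For $k\in\cc^2$ we use the coordinates
\[
\alpha=k_1+ik_2,\quad \beta=k_1-ik_2,\qquad\text{or}\qquad \zeta=\alpha-\bar\beta,\quad \theta=\bar\beta .
\]
Thus $\zeta=2i({\rm Im}\,k_1+i\,{\rm Im}\,k_2)$, and we say that $k$ lies \emph{over} $\zeta$. We have
\[
e^{ik\cdot x}=e_\zeta\, e^{i\theta\cdot x},\qquad e_\zeta:=e^{i\zeta\bar z/2},\qquad |e_\zeta|\leq e^{|\zeta||x|/2}.
\]
Translation by $b\in\Gamma^*$ fixes $\zeta$ and replaces $\theta$ by $\theta+b$. The manifold $\mc M=\cc^2/\Gamma^*$ is biholomorphic to $(\cc\setminus\{0\})^2$, and the map $\zeta:\mc M\to\cc$ is proper.

The operators
\[
L(k)=e^{-ik\cdot x}L_0e^{ik\cdot x}=(D_++\alpha)(D_-+\beta)+q:\ H^2(\T)\to L^2(\T)
\]
form a holomorphic family of Fredholm operators of index $0$, and
\begin{equation}\label{symm}
L(k+b)=e^{-ib\cdot x}L(k)e^{ib\cdot x},\qquad L(k)^t=L(-k),\qquad L(k)^*=L(\bar k).
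\end{equation}
The \emph{complex Fermi curve} $Z\subset\mc M$ is the set where $L(k)$ is not invertible. It is invariant under $k\mapsto-k$ and $k\mapsto\bar k$. Lemma \ref{schur} below shows that $Z\neq\mc M$. By analytic Fredholm theory, $Z$ is therefore an analytic set of pure dimension one, and $L(k)^{-1}$ is meromorphic.

We shall use the Hilbert spaces
\[
X_\zeta=e_\zeta\cjg x\cjd^{-2}L^2(\rr^2),\qquad Y_\zeta=e_\zeta\cjg x\cjd^{2}L^2(\rr^2).
\]
The dual of $X_\zeta$ is $Y_{-\zeta}$. For $f\in X_\zeta$ and $k$ over $\zeta$, the Floquet transform and its inversion formula are
\[
\hat f(k)(x)=\sum_{\ell\in\Gamma}e^{-ik\cdot(x+\ell)}f(x+\ell),\qquad f=\frac1{4\pi^2}\int_{\T^*}e^{ik\cdot x}\hat f(k)\,d\theta ,
\]
where $d\theta$ is Lebesgue measure. Let $K(\theta)$ be an integrable family of bounded operators on $L^2(\T)$ with the periodicity in \eqref{symm}, and put
\[
\Op_\zeta(K)f=\frac1{4\pi^2}\int_{\T^*}e^{ik\cdot x}K(\theta)\hat f(k)\,d\theta .
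\]
Since $\sum_\ell\cjg\ell\cjd^{-4}<\infty$, we have $\|\hat f(k)\|_{L^2(\T)}\leq C\|f\|_{X_\zeta}$ and $\|e^{ik\cdot x}v\|_{Y_\zeta}\leq C\|v\|_{L^2(\T)}$. Hence, uniformly in $\zeta$,
\begin{equation}\label{opbound}
\|\Op_\zeta(K)\|_{X_\zeta\to Y_\zeta}\leq C\int_{\T^*}\|K(\theta)\|\,d\theta .
\end{equation}
If $w$ and $L_0w$ belong to $X_\zeta$, then interior elliptic estimates show that the derivatives of $w$ up to order two belong to $X_\zeta$, and $\widehat{L_0w}(k)=L(k)\hat w(k)$.

For a convex open set $U\subset\cc$, define
\[
\mc S_U=\bigcap_{\zeta\in U}e_\zeta L^2(\rr^2),\qquad \mc E_U=\sum_{\zeta\in U}e_\zeta L^2(\rr^2)\quad\text{(finite sums)}.
\]
As $U$ is open, $\mc S_U\subset X_\zeta$ and $Y_\zeta\subset\mc E_U$ for every $\zeta\in U$. The transform of $f\in\mc S_U$ is holomorphic in $k$ over $U$. Conversely, let $v(k)$ be holomorphic over $U$, with $v(k+b)=e^{-ib\cdot x}v(k)$. By Cauchy's theorem the inversion formula produces a function which does not depend on $\zeta\in U$, and by Plancherel's theorem this function lies in $\mc S_U$. These are the usual Paley--Wiener properties of the Floquet transform \cite{Ku}. Finally, by inserting cutoffs $\chi(x/r)$ and letting $r\to\infty$, we get
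\begin{equation}\label{green}
\cjg L_0w,v\cjd=0\qquad\text{if }\ w,L_0w\in\mc S_U,\quad v\in\mc E_{-U},\quad L_0v=0 .
\end{equation}

\subsection{The Fermi curve at infinity}
Fix a basis $b_1,b_2$ of $\Gamma^*$ and write $\|t_1b_1+t_2b_2\|=\max(|t_1|,|t_2|)$. Let
\[
\Omega_n=\{\zeta\in\cc;\ \|\zeta\|<n+\tfrac12\},\qquad n=0,1,2,\dots
\]
Choose $\delta>0$ so that $\{|\zeta|\leq5\delta\}\subset\Omega_0$. Then $|b|>10\delta$ for $b\in\Gamma^*\setminus\{0\}$. Set
\[
m=1+\|q\|_{L^\infty},\qquad R=8m/\delta+4\delta,
\]
and consider the two regions
\[
\begin{split}
O_+&=\{|\beta|<2\delta,\ |\alpha|>R,\ \dist(\alpha,\Gamma^*)>\delta\},\\
O_-&=\{|\alpha|<2\delta,\ |\beta|>R,\ \dist(\bar\beta,\Gamma^*)>\delta\}.
\end{split}
\]

\begin{lemma}\label{schur}
On $O_+$ there are holomorphic families of operators $K_+:L^2(\T)\to H^2(\T)$, of functions $\phi_+,\phi_+^*\in L^2(\T)$ and of scalars $n_+$, $h_+$, with $h_+$ depending only on $\alpha$, such that the following holds. If $\beta=h_+(\alpha)$, then $\phi_+\neq0$ and $L(k)\phi_+=0$. Otherwise $L(k)$ is invertible and
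\begin{equation}\label{inverse}
L(k)^{-1}=K_++\frac{\phi_+\otimes\phi_+^*}{\alpha\, n_+\,(\beta-h_+(\alpha))}.
\end{equation}
Moreover $\|(D_++\alpha)K_+\|\leq2/\delta$ and
\[
\|K_+\|\leq\frac8{\delta|\alpha|},\qquad \|\phi_+-1\|,\ \|\phi_+^*-1\|\leq\frac{8m}{\delta|\alpha|},\qquad |h_+|\leq\frac{2m}{|\alpha|},\qquad |n_+-1|\leq\frac{4m}{\delta|\alpha|}.
\]
On $O_-$ there are families $K_-,\phi_-,\phi_-^*,n_-,h_-$ with the same properties after $\alpha$ and $\beta$ are exchanged, except that the first estimate keeps the form $\|(D_++\alpha)K_-\|\leq2/\delta$.
\end{lemma}
\begin{proof}
The operator $(D_++\alpha)(D_-+\beta)$ multiplies $e^{ib\cdot x}$ by $p_b=(\alpha+b)(\beta+\bar b)$. Since $|\alpha+b|+|\bar\beta+b|\geq|\zeta|$,
\begin{equation}\label{pb}
|p_b|\geq\tfrac12|\zeta|\min(|\alpha+b|,|\bar\beta+b|).
\end{equation}
On $O_+$ this gives $|p_b|\geq\delta|\alpha|/4\geq2m$ for $b\neq0$. Let $P$ be the projection onto functions of mean zero. By a Neumann series, $PL(k)P$ is invertible on $\Ran P$, and $K_+=(PL(k)P)^{-1}P$ has norm at most $8/(\delta|\alpha|)\leq1/m$. The identity
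\[
(D_++\alpha)K_+=(D_-+\beta)^{-1}P(1-qK_+)
\]
gives the first estimate, because $|\beta+\bar b|>\delta$ for $b\neq0$. This last inequality also holds on $O_-$.

Put $\phi_+=1-K_+q$, $\phi_+^*=1-K_+^tq$ and $s=\alpha\beta+\cjg q,\phi_+\cjd$. The function $\phi_+$ has mean $1$, and
\[
L(k)\phi_+=s,\qquad L(k)K_+f=f-\cjg\phi_+^*,f\cjd .
\]
So $L(k)$ is invertible exactly when $s\neq0$, with inverse $K_++s^{-1}\phi_+\otimes\phi_+^*$.

We have $|s-\alpha\beta|\leq2m$. By Rouch\'e's theorem, $s(\alpha,\cdot)$ has exactly one zero $h_+(\alpha)$ in $|\beta|<2\delta$. This zero is simple, depends holomorphically on $\alpha$, and satisfies $|h_+|\leq2m/|\alpha|\leq\delta/4$. Write $s=\alpha n_+(\beta-h_+)$. For $|\beta|\geq3\delta/2$,
\[
|n_+-1|=\frac{|s-\alpha\beta+\alpha h_+|}{|\alpha||\beta-h_+|}\leq\frac{4m}{\delta|\alpha|},
\]
and the maximum principle extends this bound to $|\beta|<3\delta/2$. The proof on $O_-$ is the same.
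\end{proof}

Let $n_0$ be the least integer such that $\{|\zeta|\leq2R\}\subset\Omega_{n_0}$, and define
\[
\mc G=\{\zeta\in\cc\setminus\overline{\Omega}_{n_0};\ \dist(\zeta,\Gamma^*)>4\delta\}.
\]
This set is open, connected and symmetric about $0$. From now on, constants in estimates may depend on $\Gamma$, $q$ and the defects, but not on $\zeta$.

\begin{prop}\label{sheets}
Over each $\zeta\in\mc G$ there are exactly two points of $Z$. They have representatives $k_\pm(\zeta)\in O_\pm$ which are real analytic in $\zeta$, and whose $\theta$-coordinates satisfy
\begin{equation}\label{thetapm}
\theta_+=O(|\zeta|^{-1}),\qquad \theta_-=-\zeta+O(|\zeta|^{-1}).
\end{equation}
The first derivatives of the remainders are also $O(|\zeta|^{-1})$. We have $\overline{k_\pm(\zeta)}=k_\mp(-\zeta)$. For all other $k$ over $\zeta$,
\begin{equation}\label{fibre}
|\zeta|\,\|L(k)^{-1}\|+\|(D_++\alpha)L(k)^{-1}\|\leq\frac C{|\theta-\theta_+|}+\frac C{|\theta-\theta_-|},
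\end{equation}
where distances are taken in $\T^*$.
\end{prop}
\begin{proof}
Over $\zeta$ we have $\alpha=\zeta+\theta$ and $\beta=\bar\theta$. The discs $|\theta|\leq\delta$ and $|\theta+\zeta|\leq\delta$ are disjoint in $\T^*$. Outside them, \eqref{pb} gives $|p_b|\geq\delta|\zeta|/2\geq 8m$ for all $b$. So $L(k)$ is invertible there, and \eqref{fibre} follows from a Neumann series and the identity
\begin{equation}\label{firstorder}
(D_++\alpha)L(k)^{-1}=(D_-+\beta)^{-1}(1-qL(k)^{-1}).
\end{equation}

The first disc lies in $O_+$. On it, Cauchy's inequality gives
\[
|h_+'(\zeta+\theta)|\leq\frac{2m}{\delta(|\zeta|-2\delta)}\leq\frac14 .
\]
Hence $\theta\mapsto\overline{h_+(\zeta+\theta)}$ is a contraction of this disc. Its fixed point $\theta_+$ has the stated properties by the implicit function theorem, and $|\beta-h_+(\alpha)|\geq\frac34|\theta-\theta_+|$. Now \eqref{fibre} follows from \eqref{inverse}, since $(D_++\alpha)\phi_+=\alpha-(D_++\alpha)K_+q=O(|\zeta|)$. The second disc lies in $O_-$ and is treated in the same way.

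Conjugation acts by $(\alpha,\beta)\mapsto(\bar\beta,\bar\alpha)$. It preserves $Z$, reverses $\zeta$ and exchanges the two discs, which gives $\overline{k_\pm(\zeta)}=k_\mp(-\zeta)$.
\end{proof}

The sets $k_\pm(\mc G)$ are disjoint open subsets of the smooth part of $Z$. We call them the two \emph{sheets}.

\subsection{Division in a window}
By a \emph{window} we mean one of the parallelograms
\[
U_*=\Omega_{n_0+2},\qquad U_b=b+\Omega_1\quad(b\in\Gamma^*,\ \|b\|\geq n_0+2).
\]
The windows cover $\cc$. If $U$ is a window, then so is $-U$, the set $U\cap\mc G$ is connected, and $U\setminus\mc G$ is compact. We fix the constant of Theorem \ref{mainth} so that
\begin{equation}\label{rate}
\operatorname{diam}U_*\leq C_\Gamma m\leq\gamma .
\end{equation}
This is possible because $n_0\leq Cm$ with $C$ depending only on $\Gamma$.

Let $Z_U$ be the part of $Z$ over $U$. We call $\Lambda\subset Z_U$ a \emph{uniqueness set for $U$} if no proper closed analytic subset of $Z_U$ contains it. In that case $-\Lambda$ is a uniqueness set for $-U$.

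\begin{lemma}\label{components}
Let $U$ be a window.\\
(i) Each irreducible component of $Z_U$ contains $k_+(U\cap\mc G)$ or $k_-(U\cap\mc G)$.\\
(ii) If $O\subset U\cap\mc G$ is open and non-empty, then $Z_O$ is a uniqueness set for $U$.\\
(iii) Each infinite subset of $F_\la$ is a uniqueness set for $U_*$.
\end{lemma}
\begin{proof}
A component with no point over $\mc G$ would lie over the compact set $U\setminus\mc G$. It would then be a compact curve in $(\cc\setminus\{0\})^2$, which the maximum principle excludes. So the component meets one of the sets $k_\pm(U\cap\mc G)$. That set is connected and consists of smooth points, hence it is contained in the component. This proves (i), and (ii) follows because $Z_O$ contains an open piece of each sheet.

Let $I\subset F_\la$ be infinite. By (i), $Z_{U_*}$ has at most two components, so one of them, say $Z'$, contains infinitely many points of $I$. These points lie in a compact set and also belong to the conjugate of $Z'$. Thus $Z'$ is equal to its conjugate. Since conjugation exchanges the sheets, $Z'$ contains both of them over $U_*\cap\mc G$, and $Z'=Z_{U_*}$ by (i). A proper analytic subset of an irreducible curve is locally finite, so it cannot contain $I$.
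\end{proof}

The next lemma is a version of the argument of \cite{KuVa}, localized to a window.

\begin{lemma}\label{division}
Let $\Lambda$ be a uniqueness set for a window $U$, and let $f\in\mc S_U$. Assume that $\cjg f,\psi\cjd=0$ for all Bloch waves $\psi$ with quasimomentum in $-\Lambda$. Then $f=L_0w$ for some $w\in\mc S_U$.
\end{lemma}
\begin{proof}
Let $\rho$ be a local reduced defining function of $Z$. We claim that $\mc R=\rho L(k)^{-1}$ is holomorphic over $U$. At a smooth point of $Z$, expand $L(k)^{-1}$ in a Laurent series in $\rho$. The coefficients are holomorphic along $Z$. Therefore the smooth points near which the pole is at most simple form an open and closed subset of the smooth part of $Z_U$. By \eqref{inverse} this subset contains the sheets, so it is the whole smooth part by Lemma \ref{components}(i). The singular points of $Z$ are isolated, and Hartogs' theorem proves the claim.

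For $\phi\in\ker L(-k)$ we have $\cjg f,e^{-ik\cdot x}\phi\cjd=\int_\T\hat f(k)\phi$. By \eqref{symm}, the hypothesis thus says that $\hat f(k)\in\Ran L(k)$ for $k\in\Lambda$. Since $\mc RL=\rho$, the function $\mc R\hat f$ vanishes on $\Lambda$. Its zero set on the Fermi curve is periodic and does not depend on the choice of $\rho$. It therefore defines a closed analytic subset of $Z_U$, which must be all of $Z_U$.

It follows that $L(k)^{-1}\hat f(k)=\mc R\hat f/\rho$ extends holomorphically across the smooth points of $Z_U$, and then across the singular ones. It takes values in $H^2(\T)$ and has the periodicity of a Floquet transform. Its inverse transform is the required $w$.
\end{proof}

\section{Green operators for linear weights}\label{sec_green}

\subsection{Construction and estimates}
\begin{definition}
A Green operator at $\zeta\in\cc$ is a bounded operator $G:X_\zeta\to Y_\zeta$ such that $L_0G={\rm Id}$, and $GL_0w=w$ whenever $w,L_0w\in X_\zeta$.
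\end{definition}
Such an operator is continuous into $H^2_{\rm loc}$. If $\la$ is admissible, then $R^+$ is a Green operator at $0$. Indeed, with $R_\eps=(L_0-i\eps)^{-1}$, it suffices to let $\eps\to0$ in $L_0R_\eps f=f+i\eps R_\eps f$ and in $R_\eps L_0w=w+i\eps R_\eps w$.

For $\zeta\in\mc G$ we define
\[
G_\zeta=\Op_\zeta(L(k)^{-1}).
\]
We also need the Cauchy transform $\mc C=\Op_0((D_-+\bar\theta)^{-1})$. It is bounded from $X_0$ to $Y_0$ by \eqref{opbound}, and $D_-\mc C={\rm Id}$. Expanding in Fourier series on $\T$ shows that $\mc C$ is the Fourier multiplier with symbol $1/\bar\xi$.

\begin{prop}\label{greenest}
For $\zeta\in\mc G$, the operator $G_\zeta$ is a Green operator at $\zeta$, and
\[
\|G_\zeta\|_{X_\zeta\to Y_\zeta}\leq C|\zeta|^{-1},\qquad \|D_+G_\zeta-e_\zeta\,\mc C\,e_{-\zeta}\|_{X_\zeta\to Y_\zeta}\leq C|\zeta|^{-1/2}.
\]
\end{prop}
\begin{proof}
The first estimate follows from \eqref{opbound} and \eqref{fibre}. The two identities required of a Green operator hold for almost every $\theta$ and can be integrated.

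The operator in the second estimate is $\Op_\zeta(K)$ with
\[
K=(D_++\alpha)L(k)^{-1}-(D_-+\beta)^{-1}.
\]
Let $\eps=|\zeta|^{-1/2}$. On the set $\dist(\theta,\Gamma^*)<\eps$ we estimate the two terms separately. By \eqref{fibre}, the norm of each has integral $O(\eps)$ there. On the complement, \eqref{firstorder} gives $\|K\|\leq m\eps^{-1}\|L(k)^{-1}\|$, whose integral is $O(\eps^{-1}|\zeta|^{-1})=O(\eps)$.
\end{proof}

\subsection{Dependence on the weight}
For $\zeta\in\mc G$ we evaluate the families of Lemma \ref{schur} at $k_\pm(\zeta)$ and set
\[
\psi_\pm=e^{ik_\pm\cdot x}\phi_\pm\in Y_\zeta,\qquad \psi_\pm^*=e^{-ik_\pm\cdot x}\phi_\pm^*\in Y_{-\zeta}.
\]
Let $\tau_+(\zeta)$ be the $\alpha$-coordinate of $k_+(\zeta)$, and let $\tau_-(\zeta)$ be the $\beta$-coordinate of $k_-(\zeta)$. We define two real analytic $1$-forms on $\mc G$ by
\[
\omega_\pm=-\frac{d\tau_\pm}{4\pi\,\tau_\pm n_\pm}.
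\]
By Lemma \ref{schur} and Proposition \ref{sheets},
\begin{equation}\label{forms}
\omega_+=-\frac{d\zeta}{4\pi\zeta}+O(|\zeta|^{-2}),\qquad \omega_-=-\frac{d\bar\zeta}{4\pi\bar\zeta}+O(|\zeta|^{-2}).
\end{equation}

To compare different values of $\zeta$, fix $\zeta_0\in\cc$ and put
\begin{equation}\label{fixedspaces}
\mc X=e_{\zeta_0}e^{-\gamma|x|/2}L^2(\rr^2),\qquad \mc Y=e_{\zeta_0}e^{\gamma|x|/2}L^2(\rr^2).
\end{equation}
If $|\zeta-\zeta_0|<\gamma$, then $\mc X\subset X_\zeta$ and $Y_\zeta\subset\mc Y$ continuously.

\begin{prop}\label{derivative}
On $\mc G\cap\{|\zeta-\zeta_0|<\gamma\}$, the family $G_\zeta:\mc X\to\mc Y$ is real analytic and
\begin{equation}\label{dG}
dG_\zeta=\sum_\pm(\psi_\pm\otimes\psi_\pm^*)\,\omega_\pm .
\end{equation}
\end{prop}
\begin{proof}
Let $f,g\in L^2$ have compact support. Then
\[
N(\zeta):=4\pi^2\cjg g,G_\zeta f\cjd=\int_{\T^*}\mu(k)\,d\theta,\qquad \mu(k)=\int_\T\hat g(-k)\,L(k)^{-1}\hat f(k).
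\]
The function $\mu$ is meromorphic on $\mc M$. By \eqref{fibre} it is uniformly integrable in $\theta$ for $\zeta$ in compact subsets of $\mc G$, so $N$ is continuous.

Since $\alpha=\zeta+\theta$ and $\bar\beta=\theta$, the coordinate vector fields are related by $\pl_{\bar\zeta}=\pl_{\bar\alpha}$ and $\pl_\zeta=\pl_\theta-\pl_{\bar\beta}$. Hence, in the sense of distributions on $\mc G$,
\begin{equation}\label{dN}
dN=-\Big(\int_{\T^*}\pl_{\bar\beta}\mu\,d\theta\Big)d\zeta+\Big(\int_{\T^*}\pl_{\bar\alpha}\mu\,d\theta\Big)d\bar\zeta .
\end{equation}
Only the two sheets contribute. Near the first one, \eqref{inverse} shows that $\mu-r_+(\alpha)/v$ is holomorphic, where
\[
v=\beta-h_+(\alpha),\qquad r_+=\frac{\cjg g,\psi_+\cjd\cjg\psi_+^*,f\cjd}{\tau_+n_+},
\]
and $r_+$ is viewed as a holomorphic function of the coordinate $\alpha$ on the sheet. If $\delta_0$ is the Dirac mass in $\cc$, then
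\[
\pl_{\bar\beta}\mu=\pi r_+\,\delta_0(v),\qquad \pl_{\bar\alpha}\mu=-\pi r_+\overline{h_+'}\,\delta_0(v).
\]
The Jacobian of $\theta\mapsto v=\bar\theta-h_+(\zeta+\theta)$ has absolute value $1-|h_+'|^2$. So this sheet contributes
\[
-\pi r_+\,\frac{d\zeta+\overline{h_+'}\,d\bar\zeta}{1-|h_+'|^2}=-\pi r_+\,d\tau_+
\]
to \eqref{dN}. The equality is obtained by differentiating $\zeta=\tau_+-\overline{h_+(\tau_+)}$. On the second sheet we take $v=\alpha-h_-(\beta)$, define $r_-$ in the same way, and use $\zeta=h_-(\tau_-)-\bar\tau_-$. The contribution is
\[
\pi r_-\,\frac{\overline{h_-'}\,d\zeta+d\bar\zeta}{1-|h_-'|^2}=-\pi r_-\,d\tau_- .
\]

Thus $N$ is of class $C^1$, and \eqref{dG} holds when tested against $f$ and $g$. The right side of \eqref{dG} is real analytic with values in the bounded operators from $\mc X$ to $\mc Y$. Integrating along paths and using the density of compactly supported functions, we find that $G_\zeta$ is a primitive of it in operator norm.
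\end{proof}

\section{Complex geometric optics in a perturbed crystal}\label{sec_cgo}

Let $W_1,W_2$ be as in Theorem \ref{mainth}, and put
\[
L_j=L_0+W_j,\qquad Q=W_1-W_2 .
\]
Multiplication by $W_j$ is bounded from $Y_\zeta$ to $X_\zeta$, uniformly in $\zeta$, and from $\mc Y$ to $\mc X$. By \eqref{rate}, it also maps $\mc E_U$ into $\mc S_U$ for every window $U$.

We say that a Green operator $G$ at $\zeta$ is \emph{regular} if $1+GW_j$ is invertible on $Y_\zeta$ for $j=1,2$. Equivalently, $1+W_jG$ is invertible on $X_\zeta$. In that case we define
\[
G^j=(1+GW_j)^{-1}G=G(1+W_jG)^{-1},
\]
so that
\begin{equation}\label{inverses}
(1+GW_j)^{-1}=1-G^jW_j,\qquad (1+W_jG)^{-1}=1-W_jG^j .
\end{equation}
We have $L_j=L_0(1+GW_j)$, and $L_jw=(1+W_jG)L_0w$ whenever $w,L_jw\in X_\zeta$. Therefore
\begin{equation}\label{twosided}
L_jG^j={\rm Id},\qquad G^jL_jw=w\quad\text{if }w,L_jw\in X_\zeta .
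\end{equation}
A point $\zeta\in\mc G$ is called regular if $G_\zeta$ is regular.

\begin{lemma}\label{regular}
All sufficiently large $\zeta\in\mc G$ are regular. The regular points form an open dense subset of $\mc G$.
\end{lemma}
\begin{proof}
The first statement follows from Proposition \ref{greenest}. For the second, fix $\zeta_0\in\mc G$ and use the spaces \eqref{fixedspaces}. For $\zeta$ near $\zeta_0$, the operator $G_\zeta W_j$ maps $\mc Y$ continuously into $Y_\zeta\cap H^2_{\rm loc}$. By Rellich's theorem and the decay of the ratio of the weights, it is compact on $\mc Y$. Since it factors through $Y_\zeta$, the operator $1+G_\zeta W_j$ is invertible on $\mc Y$ if and only if it is invertible on $Y_\zeta$.

By Proposition \ref{derivative} and analytic Fredholm theory, the non-regular points near $\zeta_0$ are the zeros of a real analytic function. So the set of non-regular points is closed in $\mc G$, and its interior is both open and closed. As $\mc G$ is connected and contains regular points, this interior is empty.
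\end{proof}

\begin{prop}\label{cgo}
For regular $\zeta$, set
\[
u_\pm=\psi_\pm-G^1_\zeta W_1\psi_\pm,\qquad u_\pm^*=\psi_\pm^*-(G^1_\zeta)^tW_1\psi_\pm^* .
\]
Then $L_1u_\pm=0$. On the regular points with $|\zeta-\zeta_0|<\gamma$, the family $G^1_\zeta:\mc X\to\mc Y$ is real analytic and
\begin{equation}\label{dG1}
dG^1_\zeta=\sum_\pm(u_\pm\otimes u_\pm^*)\,\omega_\pm .
\end{equation}
As $\zeta\to\infty$ in $\mc G$,
\begin{equation}\label{cgoest}
\|u_\pm-e_\zeta e^{i\theta_\pm\cdot x}\|_{Y_\zeta}+\|u_\pm^*-e_{-\zeta}e^{-i\theta_\pm\cdot x}\|_{Y_{-\zeta}}=O(|\zeta|^{-1}).
\end{equation}
\end{pr op}
\begin{proof}
The equation follows from \eqref{twosided}, since $L_1\psi_\pm=W_1\psi_\pm$. Differentiating $G^1_\zeta=(1+G_\zeta W_1)^{-1}G_\zeta$ and using \eqref{inverses}, we obtain
\[
dG^1_\zeta=(1-G_\zeta^1W_1)\,dG_\zeta\,(1-W_1G^1_\zeta).
\]
Together with \eqref{dG}, this is \eqref{dG1}. Finally, $G^1_\zeta:X_\zeta\to Y_\zeta$ and its transpose $X_{-\zeta}\to Y_{-\zeta}$ have norm $O(|\zeta|^{-1})$. So \eqref{cgoest} follows from the bounds on $\phi_\pm-1$ and $\phi_\pm^*-1$ in Lemma \ref{schur}.
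\end{proof}

\section{Scattering in a periodic medium}\label{sec_scattering}

From now on $\la$ is admissible. We first check that the amplitude \eqref{amplitude} is well defined, with $u\in Y_0$.

\begin{lemma}\label{solvable}
The Green operator $R^+$ is regular.
\end{lemma}
\begin{proof}
The operator $W_jR^+$ is compact on $X_0$, so it suffices to show that $1+W_jR^+$ is injective. Let $f\in X_0$ and $u=R^+f$ satisfy $f=-W_ju$. Then $f\in\mc S_{U_*}$, and
\[
\int\bar f\,R^+f=-\int W_j|u|^2
\]
is real. By Lemma \ref{app}, $f$ annihilates all Bloch waves of quasimomentum $-k$ for infinitely many $k\in F_\la$. Lemmas \ref{components}(iii) and \ref{division} give $f=L_0w$ with $w\in\mc S_{U_*}$. Hence $u=w\in\mc S_{U_*}$ and $L_ju=0$. By Lemma \ref{regular} there is a regular point $\zeta\in U_*$, and \eqref{twosided} gives $u=G^j_\zeta L_ju=0$. Thus $f=0$.
\end{proof}

The following notion replaces the equality of Cauchy data.

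\begin{definition}
A window $U$ is matched if, for each $u\in\mc E_U$ with $L_1u=0$, there is $w\in\mc S_U$ such that $L_2w=Qu$.
\end{definition}
In other words, $u+w$ solves the second equation. By \eqref{twosided}, $w=G^2_\zeta Qu$ for every regular $\zeta\in U$. So in a matched window
\begin{equation}\label{independent}
G^2_\zeta Qu=G^2_{\zeta'}Qu\qquad\text{if }\ u\in\mc E_U,\quad L_1u=0,\quad \zeta,\zeta'\in U\text{ are regular}.
\end{equation}

To a regular Green operator $G$ at a point of $U$ we associate the operators
\[
T_j=W_j(1+GW_j)^{-1}=W_j-W_jG^jW_j:\ \mc E_U\to\mc S_U .
\]
Their transposes $T_j^t=W_j-W_j(G^j)^tW_j$ map $\mc E_{-U}$ into $\mc S_{-U}$. When $G=R^+$, we have $a_{W_j}(\psi,\psi')=\cjg\overline{\psi'},T_j\psi\cjd$.

\begin{lemma}\label{criterion}
Let $G$ be a regular Green operator at a point of a window $U$.\\
(i) If $U$ is matched, then $\cjg\psi',(T_1-T_2)\psi\cjd=0$ for all Bloch waves $\psi$ and $\psi'$ with quasimomenta in $Z_U$ and $-Z_U$ respectively.\\
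(ii) Conversely, let $\Lambda,\Lambda'$ be uniqueness sets for $U$. If this equality holds for quasimomenta in $\Lambda$ and $-\Lambda'$ respectively, then $U$ is matched.
\end{lemma}
\begin{proof}
By \eqref{inverses}, $1+GW_j$ is bijective on $\mc E_U$, and $1+W_jG$ is bijective on $\mc S_U$. So $u\mapsto v=(1+GW_1)u$ is a bijection between the null spaces of $L_1$ and $L_0$ in $\mc E_U$. We have
\[
(1+W_2G)(T_1-T_2)(1+GW_1)=(1+W_2G)W_1-W_2(1+GW_1)=Q .
\]
For $w\in\mc S_U$, the equation $L_2w=Qu$ is therefore equivalent to $L_0w=(T_1-T_2)v$. Hence $U$ is matched if and only if
\begin{equation}\label{Trange}
(T_1-T_2)v\in L_0\mc S_U\qquad\text{for all }v\in\mc E_U\text{ with }L_0v=0 .
\end{equation}
Statement (i) now follows from \eqref{green}.

For (ii), let $\psi'$ be a Bloch wave with quasimomentum in $-\Lambda'$. The function $g=(T_1^t-T_2^t)\psi'\in\mc S_{-U}$ annihilates the Bloch waves with quasimomentum in $\Lambda$. By Lemma \ref{division} in the window $-U$, it belongs to $L_0\mc S_{-U}$. For $v$ as in \eqref{Trange}, formula \eqref{green} then gives
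\[
\cjg\psi',(T_1-T_2)v\cjd=\cjg g,v\cjd=0 .
\]
Since $\psi'$ was arbitrary, Lemma \ref{division} in the window $U$ yields \eqref{Trange}.
\end{proof}

\begin{prop}\label{allmatched}
Under the assumptions of Theorem \ref{mainth}, every window is matched.
\end{prop}
\begin{proof}
As $V$ is real, conjugation exchanges the Bloch waves of real quasimomenta $k$ and $-k$. By Lemmas \ref{components}(iii) and \ref{solvable}, we can apply Lemma \ref{criterion}(ii) with $G=R^+$, $\Lambda=I$ and $\Lambda'=I'$. Thus $U_*$ is matched.

Now let $U'$ be matched, and let $U$ be a window such that $O=U\cap U'\cap\mc G$ is non-empty. Choose a regular point $\zeta\in O$ and use $G=G_\zeta$ in both windows. Lemma \ref{criterion}(i) for $U'$ gives $\cjg\psi',(T_1-T_2)\psi\cjd=0$ for quasimomenta in $Z_O$ and $-Z_O$. By Lemmas \ref{components}(ii) and \ref{criterion}(ii), $U$ is matched. Every window is reached from $U_*$ in finitely many such steps.
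\end{proof}

\section{Identifying the defect}\label{sec_identify}

We keep the assumptions of Theorem \ref{mainth}. For regular $\zeta$, define
\[
w_\pm=G^2_\zeta Qu_\pm .
\]
For large $n$, the positively oriented contour $\pl\Omega_n$ consists of regular points. It may enclose non-regular points, and it certainly encloses points outside $\mc G$. The next lemma shows that none of them contribute.

\begin{lemma}\label{loop}
For all large $n$ and all compactly supported $f\in L^2$,
\begin{equation}\label{loopid}
\oint_{\pl\Omega_n}\sum_\pm\cjg u_\pm^*,f\cjd\,w_\pm\,\omega_\pm=0\qquad\text{in }H^2_{\rm loc}(\rr^2).
\end{equation}
\end{lemma}
\begin{proof}
For two regular points $\zeta,\zeta'$ in a common window $U$, put
\[
M(\zeta,\zeta')=G^2_\zeta\,Q\,(G^1_{\zeta'}-G^1_\zeta)f .
\]
This does not depend on $U$. The function $(G^1_{\zeta'}-G^1_\zeta)f$ lies in $\mc E_U$ and is annihilated by $L_1$. By Proposition \ref{allmatched} and \eqref{independent}, the factor $G^2_\zeta$ may be replaced by $G^2_{\zeta''}$ for any regular $\zeta''\in U$. Consequently $M$ is antisymmetric, and its sum along any closed chain of regular points in one window is zero.

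Tile $\cc$ by the cells $b+\overline\Omega_0$, $b\in\Gamma^*$. Each vertex $v$ of the tiling with $\|v\|\geq n_0+\frac32$ lies in $\mc G$. Using Lemma \ref{regular}, choose a regular point $\zeta_v$ which belongs to all of the finitely many windows containing $v$. We take $\zeta_v=v$ if $v$ is regular. To an oriented edge from $v$ to $v'$ we assign $M(\zeta_v,\zeta_{v'})$.

The parallelogram $\overline\Omega_n$ is the union of $\overline\Omega_{n_0+1}\subset U_*$ and of the cells $b+\overline\Omega_0\subset U_b$ with $n_0+2\leq\|b\|\leq n$. The sum of the assigned values around each of these pieces is zero. When we add these sums, the interior edges cancel. For large $n$ we are left with
\begin{equation}\label{edges}
\sum_{[v,v']\subset\pl\Omega_n}M(v,v')=0 .
\end{equation}

Fix an edge $[v,v']$ of $\pl\Omega_n$. It lies in a window, so we can use \eqref{dG1} with $\zeta_0=v$ along the whole edge. As $G^2_vQ$ is continuous from $\mc Y$ to $H^2_{\rm loc}$,
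\[
M(v,v')=\int_{[v,v']}\sum_\pm\cjg u_\pm^*,f\cjd\,(G^2_vQu_\pm)\,\omega_\pm .
\]
By \eqref{independent}, $G^2_vQu_\pm(\zeta)=w_\pm(\zeta)$ for $\zeta\in[v,v']$. In particular $w_\pm$ is continuous along the contour, with values in $H^2_{\rm loc}$, and \eqref{edges} becomes \eqref{loopid}.
\end{proof}

\begin{prop}\label{final}
We have $Q=0$.
\end{prop}
\begin{proof}
Let $\chi\in C_0^\infty(\rr^2)$ be supported in a disc $B$. Applying $\chi D_+$ to \eqref{loopid} shows that
\[
\oint_{\pl\Omega_n}\sum_\pm\big((\chi D_+w_\pm)\otimes u_\pm^*\big)\,\omega_\pm
\]
is the zero operator on $L^2(B)$. The integral converges in trace norm. Taking the trace, we get
\begin{equation}\label{trace}
\oint_{\pl\Omega_n}\sum_\pm\cjg\chi u_\pm^*,D_+w_\pm\cjd\,\omega_\pm=0 .
\end{equation}

We now let $n\to\infty$. We have $D_+w_\pm=D_+G_\zeta(1+W_2G_\zeta)^{-1}Qu_\pm$. By Proposition \ref{greenest} and \eqref{cgoest},
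\[
\|D_+w_\pm-e_\zeta\,\mc C(e^{i\theta_\pm\cdot x}Q)\|_{Y_\zeta}=O(|\zeta|^{-1/2}).
\]
Using \eqref{cgoest} once more, we find
\[
\cjg\chi u_\pm^*,D_+w_\pm\cjd=J(\theta_\pm)+O(|\zeta|^{-1/2}),
\]
where, with $\mc F$ the Fourier transform,
\[
J(\theta)=\int_{\rr^2}\chi\,e^{-i\theta\cdot x}\,\mc C(e^{i\theta\cdot x}Q)\,dx=\frac1{4\pi^2}\int_{\rr^2}\frac{\mc F\chi(-\xi)\,\mc FQ(\xi)}{\bar\xi+\bar\theta}\,d\xi .
\]
The numerator is a Schwartz function. So $J$ is continuous and tends to $0$ at infinity. By \eqref{thetapm}, $J(\theta_+)\to J(0)$ and $J(\theta_-)\to0$ uniformly on $\pl\Omega_n$.

The contour has length $O(n)$, and $|\zeta|\geq cn$ on it. Hence \eqref{forms} gives
\[
\oint_{\pl\Omega_n}|\omega_\pm|=O(1),\qquad \oint_{\pl\Omega_n}\omega_+\longrightarrow-\frac i2 .
\]
The limit of \eqref{trace} is therefore $-\frac i2J(0)=0$, that is, $\cjg\chi,\mc CQ\cjd=0$. Since $\chi$ is arbitrary, $\mc CQ=0$, and so $Q=D_-\mc CQ=0$.
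\end{proof}

This proves Theorem \ref{mainth}. Corollary \ref{cor} follows by taking $I=I'=F_\la$, with $W_2=0$ for the statement on transparency.

\begin{remark}
The reality of $W_1$ and $W_2$ was used only in Lemma \ref{solvable}. Theorem \ref{mainth} thus holds for complex defects whenever the operators $1+R^+W_j$ are invertible on $Y_0$.
\end{remark}

\section{Appendix}

The following fact was used in Lemma \ref{solvable}. Its proof does not require the real Fermi curve to be smooth or the band functions to be simple.

\begin{lemma}\label{app}
Let $\la$ be admissible and let $f\in X_0$ satisfy ${\rm Im}\int\bar f\,R^+f=0$. Then there are infinitely many $k\in F_\la$ such that $\cjg f,\psi\cjd=0$ for every Bloch wave $\psi$ of quasimomentum $-k$.
\end{lemma}
\begin{proof}
For real $k$ the operator $L(k)$ is self-adjoint. Let $\Pi_k$ be the orthogonal projection onto its kernel. As $\ker L(-k)=\overline{\ker L(k)}$, the required property of $k$ is $\Pi_k\hat f(k)=0$. By Plancherel's theorem, the hypothesis means that
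\begin{equation}\label{absorb}
\eps\int_{\T^*}\|(L(k)-i\eps)^{-1}\hat f(k)\|^2\,dk\longrightarrow0\qquad\text{as }\eps\downarrow0 .
\end{equation}

Suppose that only finitely many points of $F_\la$ have the property, and regard $F_\la$ as a periodic subset of $\rr^2$. By condition (a) and the continuity of $E_n$, there are two discs of the same radius such that $E_n<\la$ on the first and $E_n>\la$ on the second. Let $B$ be their convex hull, and let $p$ be the orthogonal projection onto a line perpendicular to the line through their centres. Every segment joining the two discs meets $F_\la$, so $p(F_\la\cap B)$ contains an interval. By countable subadditivity, there is $c>0$ such that the set
\[
A=\{k\in F_\la\cap B;\ \|\Pi_k\hat f(k)\|\geq c\}
\]
has a projection of outer measure $\sigma>0$. The $\eps$-neighbourhood of $A$ then has area at least $2\sigma\eps$.

Let $k_0\in A$ and $|k-k_0|<\eps$. Choose a unit vector $\phi\in\ker L(k_0)$ with $|(\hat f(k_0),\phi)|\geq c$, where $(\cdot,\cdot)$ is the Hermitian product of $L^2(\T)$. The $H^1$ norm of $\phi$ is bounded uniformly in $k_0\in B$, so $\|(L(k)+i\eps)\phi\|\leq C\eps$. Since $\hat f$ is continuous on $\rr^2$, for small $\eps$ we have
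\[
\frac c2\leq|(\hat f(k),\phi)|=\big|\big((L(k)-i\eps)^{-1}\hat f(k),(L(k)+i\eps)\phi\big)\big|\leq C\eps\,\|(L(k)-i\eps)^{-1}\hat f(k)\| .
\]
Thus the integrand in \eqref{absorb} is at least $c'\eps^{-2}$ on the $\eps$-neighbourhood of $A$, which is covered by a fixed number of fundamental domains. The left side of \eqref{absorb} is therefore bounded below by a positive constant, a contradiction.
\end{proof}

\end{document}
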